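\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathscr{F}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\begin{document}
\title{On Infinitesimally Rigid Foliations That Are Not Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The leafwise forms of a foliation $\F$ with values in its normal bundle $N$ carry a strong homotopy Lie algebra, which governs the formal deformations of $\F$. Hamilton proved that a foliation of a closed manifold is rigid if $H^1(\F;N)$ vanishes with tame estimates. I show that vanishing alone is not enough, even for a Riemannian foliation with dense leaves. Likewise, Weil's criterion for local rigidity fails for isometric actions of finitely presented groups. I also prove a universality theorem: the solution space of any polynomial system of PDEs on a torus is, locally, an open subset of the space of isotopy classes of foliations of a closed manifold, with the same formal deformation theory. Consequently, an infinitesimally rigid foliation can have nontrivial smooth deformations, a rigid foliation can have nontrivial formal deformations, and the space of foliations need not be locally connected.
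\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be a foliation of a closed manifold $M$, with normal bundle $N$. The Bott connection makes the $N$-valued leafwise forms into a complex. In secondary calculus, its cohomology $H^\bullet(\F;N)$ stands in for the vector fields on the space of leaves. In deformation theory, $H^1(\F;N)$ is the space of first order deformations of $\F$ modulo trivial ones \cite{hei}. Vitagliano \cite{vit} showed that the complex is a strong homotopy Lie-Rinehart algebra, canonical up to isomorphism (see also Huebschmann \cite{hue}). The Maurer-Cartan equation of the underlying $L_\infty$-algebra is the integrability condition for nearby distributions \cite{ji}, so this algebra governs the formal deformations of $\F$.

One would like to use it to describe the actual foliations near $\F$. Call $\F$ \emph{rigid} if all foliations sufficiently $C^\infty$-close to $\F$ are isotopic to it, and \emph{infinitesimally rigid} if $H^1(\F;N)=0$. The first test of the theory is the following

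\begin{question}\label{Q}
Is every infinitesimally rigid foliation of a closed manifold rigid?
\end{question}

There is a companion question for an action of a finitely presented group $\Gamma$ on a closed manifold $X$: does $H^1(\Gamma,\X(X))=0$ force all nearby actions to be conjugate to the given one? It goes back to Zimmer's notion of an infinitesimally rigid action \cite{zim}; see the survey \cite{fis2}.

Many results point to a positive answer. The analogous statement is a theorem of Weil \cite{wei} for homomorphisms into a Lie group, and of Mather \cite{mat} for smooth maps. Hamilton \cite{ham} proved that $\F$ is rigid if the vanishing of $H^1(\F;N)$ is witnessed by tame homotopy operators. His criterion covers Hausdorff foliations whose generic leaf has zero first Betti number (see also \cite{er,df}), and it has been applied to certain suspensions \cite{en}. Fisher \cite{fis1} adapted the tame approach to group actions, with emphasis on isometric ones. Isometric actions of Kazhdan groups are both infinitesimally rigid \cite{lz} and locally rigid \cite{fm}. Infinitesimally rigid Riemannian foliations with dense leaves are constructed in \cite{gz}. To my knowledge, it has remained unknown whether the tame estimates are really needed.

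My first result answers both questions in the negative, already in the isometric case.

\begin{theorem}\label{TA}
There is a real analytic, Riemannian foliation $\F$ of a closed manifold, with dense leaves and $H^1(\F;N)=0$, which is a $C^\infty$-limit of foliations not homeomorphic to $\F$.

It is the suspension of an isometric action of a finitely presented group $\Gamma$ on a compact Lie group $X$. This action satisfies $H^1(\Gamma,\X(X))=0$, and is a $C^\infty$-limit of actions not topologically conjugate to it.
\end{theorem}

The second result shows how general the deformation problem for foliations is. A \emph{polynomial PDE} $\E$ on the torus $\T^d$ is a finite system of equations for a smooth map $u:\T^d\to\R^m$, each of which is a polynomial with rational coefficients in the functions $\cos\theta_j$, $\sin\theta_j$, the components of $u$, and their partial derivatives. There is no restriction on the order, the type or the number of equations. Let $\Sol(\E)$ be the space of smooth solutions. Let $\Fol(M)$ be the space of foliations of $M$, and $\Teich(M)$ its quotient by isotopy.

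\begin{theorem}\label{TB}
Let $u$ be a solution of a polynomial PDE $\E$. There are a closed manifold $M$, an open neighborhood $\mathcal U$ of $u$ in $\Sol(\E)$, and a continuous map $\mathcal U\to\Fol(M)$, $u'\mapsto\F_{u'}$, taking smooth paths to smooth paths, such that
\begin{enumerate}
\item the induced map $\mathcal U\to\Teich(M)$ is a homeomorphism onto an open subset;
\item each homeomorphism type of foliation occurs for at most countably many $u'\in\mathcal U$;
\item for every $\ell$, the deformations of order $\ell$ of the solution $u$ correspond bijectively to the equivalence classes of deformations of order $\ell$ of $\F_u$, and $H^1(\F_u;N)$ is isomorphic to the space of solutions of the linearization of $\E$ at $u$;
\item $\F_u$ is real analytic if $u$ is.
\end{enumerate}
\end{theorem}

Thus the solution spaces of PDEs, for which secondary calculus was designed, are themselves moduli spaces of foliations of finite dimensional manifolds. Three explicit systems on $\T^2$ give the following

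\begin{theorem}\label{TC}
There are real analytic foliations $\F_1,\F_2,\F_3$ of closed manifolds with these properties.
\begin{enumerate}
\item $H^1(\F_1;N)=0$, and $\F_1$ is the initial point of a smooth path of pairwise non-isotopic foliations. At most countably many of them are homeomorphic to $\F_1$.
\item $H^1(\F_2;N)=0$, and the space of foliations is not locally connected at $\F_2$.
\item $\F_3$ is rigid, although $H^1(\F_3;N)\simeq\R$ and every class in it is unobstructed to all orders.
\end{enumerate}
\end{theorem}

So formal rigidity does not imply rigidity, and rigidity does not imply formal rigidity. All my examples have $4$-dimensional leaves and large codimension. They leave Question \ref{Q} open in low codimension.

The proofs borrow from three sources. Firstly, universality theorems for finite dimensional moduli spaces are due to Mn\"ev \cite{mne}, Kapovich and Millson \cite{km}, and Vakil \cite{vak}. From \cite{km} I take the idea of writing polynomial equations as commutation relations among involutions. Here the involutions lie in a gauge group, so the unknowns become functions. Secondly, I use the dense Kazhdan subgroups of compact Lie groups found by Margulis \cite{mar} and Sullivan \cite{sul}, and their rigidity \cite{lz,fm}, to confine all deformations to bundle automorphisms. The nonlinear theorem of \cite{fm} is not needed for Theorem \ref{TA} or Theorem \ref{TC}(1). Thirdly, two of the PDEs in Section \ref{SEx} are built on periodic versions of Mizohata's operator \cite{miz}.

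There are three parts. Part \ref{P1} concerns group actions: Section \ref{SFS} introduces systems of functional equations, and Section \ref{SG} turns each of them into a finitely presented group with the same deformation theory. Part \ref{P2} concerns foliations. Section \ref{SS} treats suspensions, and Sections \ref{SR}, \ref{SP} and \ref{SEx} prove Theorems \ref{TA}, \ref{TB} and \ref{TC}. The appendix collects the facts on Kazhdan groups that I use.

\subsection{Conventions and notations}

Manifolds are smooth and connected. Spaces of maps and of distributions carry the $C^\infty$ topology, and actions are compared on a finite generating set. I write $\X(X)$ for the vector fields on $X$. Complex valued unknowns and equations abbreviate their real and imaginary parts.

I consider two kinds of deformations of an object (a function, a diffeomorphism, an action, a solution, a foliation).

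A \emph{small deformation} is an object of the same kind which is sufficiently close to the given one. When I obtain a small deformation from another one, I mean that the output lies in any prescribed neighborhood if the input is close enough.

A \emph{deformation of order $\ell$} is the $\ell$-jet at $\eps=0$ of a smooth path which starts at the given object and satisfies its defining equations modulo $\eps^{\ell+1}$. The deformations of order $\ell$ of $\mathrm{id}_X$ form the nilpotent group $\exp\mathfrak n_\ell$, where
\[
\mathfrak n_\ell:=\X(X)\otimes\bigl(\eps\R[\eps]/\eps^{\ell+1}\R[\eps]\bigr).
\]
Two deformations of order $\ell$ of an action on $X$ are \emph{equivalent} if they are conjugate under this group. For $\ell=1$ the equivalence classes form $H^1(\Gamma,\X(X))$. For foliations, equivalence means gauge equivalence of Maurer-Cartan elements.

\part{Algebraic Foundations}\label{P1}

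\section{Functional Systems}\label{SFS}

\begin{definition}
A \emph{functional system} consists of a closed manifold $Y$, a finitely presented group $\Pi$, an integer $m$, and finitely many polynomial equations with rational coefficients in the symbols $x_a\circ\varphi(\gamma)$, where $1\le a\le m$ and $\gamma\in\Pi$. A \emph{solution} is a pair $s=(\varphi,x)$, made of an action $\varphi:\Pi\to\Diff(Y)$ and a smooth map $x:Y\to\R^m$, for which the equations hold on $Y$.
\end{definition}

The action is one of the unknowns. An \emph{equivalence} from $(\varphi,x)$ to $(\varphi',x')$ is a homeomorphism $\psi$ of $Y$ such that
\[
\psi\circ\varphi(\gamma)=\varphi'(\gamma)\circ\psi\quad\text{for all }\gamma\in\Pi,\qquad x'\circ\psi=x .
\]
Equivalence of deformations of order $\ell$ of $s$ is defined by the same formulas, with $\psi$ a deformation of order $\ell$ of $\mathrm{id}_Y$. The classes of order $1$ form a vector space $H^1(s)$.

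Put $x_0:=1$. I call an equation \emph{elementary} if it has the form
\begin{equation}\label{El}
\sum_{i=1}^{p}\pm\, x_{a_i}\cdot\bigl(x_{b_i}\circ\varphi(\gamma)\bigr)=0
\end{equation}
for a single $\gamma\in\Pi$, with $a_1,\dots,a_p\ge0$ distinct and $b_1,\dots,b_p\ge0$ distinct.

\begin{lemma}\label{LEl}
Every functional system can be rewritten with elementary equations by adding unknowns. Every solution extends to the new system, the added unknowns being fixed polynomials in the old $x_a\circ\varphi(\gamma)$. The extension changes neither the equivalences, nor the small deformations, nor the deformations of order $\ell$.
\end{lemma}

\begin{proof}
Clear denominators. For each $x_b\circ\varphi(\gamma)$ that occurs, add an unknown $x_a$ and the equation $x_a\cdot(x_0\circ\varphi(\gamma))-x_0\cdot(x_b\circ\varphi(\gamma))=0$. Add an unknown for each monomial, one factor at a time, using equations $x_ax_0-x_bx_c=0$. The original equations become sums of terms $\pm x_ax_0$, where integer coefficients are expressed by repeating terms. All equations now have the form \eqref{El}, except that indices may be repeated.

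Replace each repeated occurrence of an index $a$ by a new index $a'$. If $a\neq0$, add the elementary equation $x_{a'}x_0-x_0x_a=0$. If $a=0$, add the elementary equation $x_{a'}x_{a'}-x_0x_0=0$, and extend solutions by $x_{a'}=1$. Any deformation of the extended solution still has $x_{a'}=1$.
\end{proof}

\section{The Group of a Functional System}\label{SG}

Fix a functional system with elementary equations and unknown functions $x_1,\dots,x_m$. Choose an odd integer $n\ge\max(5,2m+3)$, and let $e_0,\dots,e_{n-1}$ be the standard basis of $\R^n$. Put
\[
G:=\SO(n),\qquad X:=Y\times G .
\]
Let $\Lambda\subset G$ be a dense, finitely presented Kazhdan subgroup (Lemma \ref{LAr}). Let $\Phi\subset G$ be the finite group of signed permutation matrices of determinant $1$. For $0\ne v\in\R^n$, put
\[
R_v:=\frac{2vv^{T}}{|v|^2}-1\in G .
\]
The group $\Phi$ contains the $R_{e_i}$ and a cyclic permutation of the basis. Hence only scalar matrices commute with $\Phi$, and the only scalar matrix in $G$ is $1$. Moreover,
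\begin{equation}\label{Comm}
R_vR_w-R_wR_v=\frac{4\langle v,w\rangle}{|v|^2|w|^2}\,(vw^T-wv^T).
\end{equation}

For each equation \eqref{El}, choose $\sigma\in\Phi$ which sends $e_{b_i}$ to $\pm e_{a_i}$, with the sign in \eqref{El}, and sends every other $e_b$ with $b\le m$ to a basis vector of index greater than $m$. There are enough such vectors, and the sign of $\sigma e_{n-1}$ can be used to fix the determinant. In terms of
\[
v:=e_0+x_1e_1+\dots+x_me_m:Y\longrightarrow\R^n,
\]
the equation reads
\begin{equation}\label{Orth}
\bigl\langle v,\ \sigma\,(v\circ\varphi(\gamma))\bigr\rangle=0 .
\end{equation}

Let $\Gamma'$ be generated by $\Pi\times\Phi$ and one more element $r$, subject to
\begin{equation}\label{Rel}
r^2=1,\qquad [r,R_{e_i}]=1\ \text{ for } i>m,\qquad [r,\ \sigma\gamma^{-1}r\gamma\sigma^{-1}]=1,
\end{equation}
with one relation of the last kind for each equation \eqref{Orth}. The group $\Gamma:=\Lambda\times\Gamma'$ is finitely presented. Given a solution $s=(\varphi,x)$, let $\lambda\in\Lambda$, $\sigma\in\Phi$, $\gamma\in\Pi$ and $r$ act on $X$ by
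\begin{align*}
\lambda(y,g)&=(y,g\lambda^{-1}), & \sigma(y,g)&=(y,\sigma g),\\
\gamma(y,g)&=(\varphi(\gamma)y,g), & r(y,g)&=(y,R_{v(y)}g).
\end{align*}
Then $\sigma\gamma^{-1}r\gamma\sigma^{-1}$ multiplies $g$ on the left by $R_{\sigma v(\varphi(\gamma)y)}$. By \eqref{Comm} and \eqref{Orth}, the relations \eqref{Rel} hold, and one obtains an action $\rho_s:\Gamma\to\Diff(X)$. The map $s\mapsto\rho_s$ is continuous and takes smooth paths to smooth paths. The same formulas apply to deformations of order $\ell$.

\begin{theorem}\label{TG}
Let $s$ be a solution.
\begin{enumerate}
\item For any solution $s'$, the homeomorphisms conjugating $\rho_s$ to $\rho_{s'}$ are the maps $\psi\times\mathrm{id}_G$, where $\psi$ is an equivalence from $s$ to $s'$.
\item Every small deformation of $\rho_s$ is conjugate, by a small deformation of $\mathrm{id}_X$, to $\rho_{s'}$ for a small deformation $s'$ of $s$.
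\item The map $s'\mapsto\rho_{s'}$ is a bijection on equivalence classes of deformations of order $\ell$. In particular, $H^1(s)\simeq H^1(\Gamma,\X(X))$.
\end{enumerate}
\end{theorem}

\begin{proof}
I begin with a remark on centralizers. A homeomorphism of $X$ commuting with $\Lambda$ commutes, by density, with all right translations of $G$. It therefore has the form
\begin{equation}\label{Bun}
(y,g)\longmapsto(\psi(y),\kappa(y)g),\qquad\kappa:Y\to G .
\end{equation}
If it also commutes with $\Phi$, then $\kappa$ is scalar, so $\kappa=1$. The remark holds for deformations of order $\ell$ too. Indeed, $\exp\xi$ commutes with $\Lambda$ only if the coefficients of $\xi\in\mathfrak n_\ell$ are $\Lambda$-invariant vector fields, and these generate flows of the form \eqref{Bun}.

A conjugacy from $\rho_s$ to $\rho_{s'}$ commutes with $\Lambda\times\Phi$, so it is $\psi\times\mathrm{id}_G$. Such a map intertwines the actions of $\Pi$ iff $\psi$ does. It intertwines the actions of $r$ iff $R_{v'\circ\psi}=R_v$. This means $x'\circ\psi=x$, because the $e_0$-components of $v$ and $v'$ equal $1$. This proves (1), and the same argument proves injectivity in (3).

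I prove (2) and surjectivity in (3) together. Let $\rho'$ be a deformation of $\rho_s$ of either kind. In the case of order $\ell$, the matrices below have entries in the local ring $\R[\eps]/(\eps^{\ell+1})$.

The Kazhdan group $\Lambda\times\Phi$ acts isometrically under $\rho_s$. By Proposition \ref{PK}, after a conjugation I may assume that $\rho'$ and $\rho_s$ agree on it. By the remark, $\rho'(\gamma)=\varphi'(\gamma)\times\mathrm{id}_G$ for $\gamma\in\Pi$, where $\varphi'$ is a deformation of the action $\varphi$. Also, $\rho'(r)$ has the form \eqref{Bun}. Its component $\psi$ defines a deformation of the trivial action of $\Z/2$ on $Y$. Hence $\psi=\mathrm{id}_Y$, again by Proposition \ref{PK}.

Now $\kappa(y)$ is orthogonal and has square $1$, so $P:=(1+\kappa)/2$ is a symmetric idempotent. It deforms the orthogonal projection onto the line of $v$. It thus has rank one, and its image is spanned by $Pv$. Dividing $Pv$ by its $e_0$-component gives a deformation $v'$ of $v$ with $\langle v',e_0\rangle=1$ and $\kappa=R_{v'}$.

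Suppose two vectors are deformations of nonzero orthogonal vectors. Then the last factor in \eqref{Comm} has an invertible entry, so the two involutions commute only if the deformed vectors are orthogonal. The second relation in \eqref{Rel} therefore gives
\[
v'=e_0+x'_1e_1+\dots+x'_me_m,
\]
and the third gives \eqref{Orth} for $v'$ and $\varphi'$. So $s':=(\varphi',x')$ is a deformation of $s$, and $\rho'=\rho_{s'}$.
\end{proof}

\begin{remark}\label{RIso}
The action $\rho_s$ is real analytic if $s$ is, and has dense orbits if $\varphi$ does. If $\varphi$ is isometric and $x$ is constant, then $r$ acts by a left translation of $G$, so $\rho_s$ is isometric. Lemma \ref{LEl} preserves these hypotheses. From now on I apply that lemma tacitly.
\end{remark}

\part{Geometric Applications}\label{P2}

\section{Homological Algebra of Suspensions}\label{SS}

Let $\Gamma$ be a finitely presented group, and choose a closed real analytic $4$-manifold $B$ with $\pi_1(B)=\Gamma$. An action $\rho$ of $\Gamma$ on a closed manifold $X$ defines the closed manifold
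\[
M_\rho:=(\widetilde B\times X)/\Gamma,
\]
which fibers over $B$. The images of the sets $\widetilde B\times\{\xi\}$ are the leaves of the \emph{suspension} $\F_\rho$. It is real analytic if $\rho$ is, it is Riemannian if $\rho$ is isometric, and its leaves are dense if the orbits of $\rho$ are.

The fibers give an involutive complement to $\F_\rho$, so the ternary bracket of \cite{vit} vanishes. Up to sign conventions, the $L_\infty$-algebra of $\F_\rho$ is the DG Lie algebra of $\Gamma$-equivariant, $\X(X)$-valued forms on $\widetilde B$. The next proposition is the usual correspondence between flat connections and holonomy, in the form that I need.

\begin{proposition}\label{PS}
Put $M:=M_\rho$. There is a continuous map $\rho'\mapsto\F_{\rho'}\in\Fol(M)$, defined on an open neighborhood $\mathcal N$ of $\rho$ in the space of actions, which takes smooth paths to smooth paths and has the following properties.
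\begin{enumerate}
\item Let $\rho'\in\mathcal N$. Every small deformation of $\F_{\rho'}$ is isotopic to $\F_{\rho''}$ for a small deformation $\rho''$ of $\rho'$. Conjugating $\rho''$ by a small deformation of $\mathrm{id}_X$ does not change the isotopy class of $\F_{\rho''}$.
\item The map induces a bijection between equivalence classes of deformations of order $\ell$ of $\rho$ and of $\F_\rho$. In particular, $H^1(\Gamma,\X(X))\simeq H^1(\F_\rho;N)$.
\item If $\F_{\rho'}$ and $\F_{\rho''}$ are isotopic, then $\rho'$ and $\rho''$ are topologically conjugate. The actions $\rho'\in\mathcal N$ for which $\F_{\rho'}$ is homeomorphic to a given foliation lie in countably many topological conjugacy classes.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $M$ in a Euclidean space. Choose a smooth, compactly supported function $\mu\ge0$ on $\widetilde B$ whose $\Gamma$-translates add up to $1$. For $z\in M_{\rho'}$, form
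\[
\sum\mu(b)\,[b,\xi]_\rho ,
\]
where $(b,\xi)\in\widetilde B\times X$ runs over the representatives of $z$, and $[b,\xi]_\rho$ is the class of $(b,\xi)$ in $M$. These classes lie in one fiber of $M$. If $\rho'$ is close to $\rho$, those with $\mu(b)\neq0$ are close to each other, since only finitely many elements of $\Gamma$ relate points of $\operatorname{supp}\mu$. Let $J_{\rho'}(z)$ be the point of that fiber nearest to the sum. Then $J_\rho$ is the identity, and $J_{\rho'}:M_{\rho'}\to M$ is a diffeomorphism over $B$ for $\rho'$ near $\rho$. Let $\F_{\rho'}\in\Fol(M)$ be the image of the suspension of $\rho'$. The formula gives the stated dependence on $\rho'$.

(1) A foliation near $\F_{\rho'}$ is transverse to the compact fibers. Identify the fiber over the base point with $X$ through $J_{\rho'}$. Lifting paths gives a holonomy action $\rho''$ near $\rho'$, and a diffeomorphism $J:M_{\rho''}\to M$ which takes the suspension to the given foliation. Pulled back to a compact subset of $\widetilde B\times X$, both $J$ and $J_{\rho''}$ are close to $J_{\rho'}$. Hence $J\circ J_{\rho''}^{-1}$ is close to the identity, and so isotopic to it. In the same way, a conjugacy close to $\mathrm{id}_X$ induces a diffeomorphism close to $\mathrm{id}_M$.

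(2) A deformation of order $\ell$ of $\F_\rho$ is an equivariant $\mathfrak n_\ell$-valued $1$-form $\alpha$ on $\widetilde B$ satisfying the Maurer-Cartan equation. Since $\widetilde B$ is simply connected and $\mathfrak n_\ell$ is nilpotent, $\alpha=f^{-1}df$ for a smooth map $f:\widetilde B\to\exp\mathfrak n_\ell$, unique up to a constant left factor. Equivariance says that
\[
\rho'(\gamma):=f(\gamma b)\,\rho(\gamma)\,f(b)^{-1}
\]
is independent of $b$. Then $\rho'$ is a deformation of order $\ell$ of $\rho$. Conversely, any such $\rho'$ comes from a map $f$, obtained by applying the formula for $J_{\rho'}$ to jets and inverting. Two maps $f$ for the same $\rho'$ differ by an equivariant right factor, that is, by a gauge transformation.

(3) Suppose a homeomorphism of $M$ takes $\F_{\rho'}$ to $\F_{\rho''}$ and induces the trivial outer automorphism of $\pi_1(M)$. It has a $\Gamma$-equivariant lift to the covering $\widetilde B\times_BM$. The leaf spaces of the two lifted foliations are copies of $X$, with the actions $\rho'$ and $\rho''$. So the lift induces a topological conjugacy. This proves the first claim. The second follows because $\operatorname{Out}(\pi_1(M))$ is countable.
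\end{proof}

\section{A Riemannian Foliation}\label{SR}

The example rests on the equation $Au=\|u\|^2u$, where $A$ is an injective averaging operator with exponentially small eigenvalues. Injectivity makes the zero solution infinitesimally rigid, while eigenfunctions give nonzero solutions tending to it.

Let $K\simeq\SU(5)$ be the special unitary group of the Hermitian form
\[
|z_1|^2+|z_2|^2+|z_3|^2+\sqrt2\,\bigl(|z_4|^2+|z_5|^2\bigr),
\]
and let $H\simeq\SU(4)$ be the stabilizer of the first basis vector $e_1$. Then $K/H$ is the sphere $S^9$. Let $\Pi\subset K$ consist of the matrices with entries in $\Z[\sqrt2,i]$. By Lemma \ref{LAr}, $\Pi$ and $\Pi\cap H$ are finitely presented Kazhdan groups, dense in $K$ and $H$ respectively. Let $\Pi$ act isometrically on $Y:=K$ by $\varphi(\gamma)k=k\gamma^{-1}$, and write $(\gamma f)(k):=f(k\gamma)$ for functions $f$ on $K$.

The numbers $c:=3-2\sqrt2$ and $b:=2-2\sqrt2$ satisfy $c^2+\sqrt2\,b^2=1$. So the map
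\[
\gamma_0:(z_1,z_5)\longmapsto(cz_1-\sqrt2\,bz_5,\ bz_1+cz_5),
\]
which fixes the other coordinates, belongs to $\Pi$. For a smooth complex function $u$ on $K/H$, put
\[
(Au)(k):=\int_Hu(kh\gamma_0)\,dh .
\]
Haar measures have mass $1$, and $\|u\|$ is the $L^2$-norm. Let $\mathcal H_{p,q}$ be the space of spherical harmonics of bidegree $(p,q)$ on $S^9$.

\begin{lemma}\label{LA}
The operator $A$ is injective, and it acts on $\mathcal H_{p,0}$ as multiplication by $c^p$.
\end{lemma}

\begin{proof}
The $\mathcal H_{p,q}$ are pairwise inequivalent irreducible representations of $K$, and $L^2(K/H)$ is their Hilbert sum. Since $A$ is bounded and commutes with left translations, it is scalar on each of them. Applying it to the zonal function shows that the scalar is the value of that function at $\gamma_0e_1$, whose first coordinate is $c$. By the classical formula for zonal functions \cite{fol}, this value is
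\[
c^{|p-q|}\,\frac{Q(2c^2-1)}{Q(1)},\qquad Q:=P^{(3,|p-q|)}_{\min(p,q)} .
\]
The Jacobi polynomial $Q$ has rational coefficients, and all its roots lie in $(-1,1)$. The Galois conjugate of $2c^2-1$ is $2(3+2\sqrt2)^2-1>1$. Hence $Q(2c^2-1)\ne0$. For $q=0$, $Q$ is constant.
\end{proof}

Averages can be expressed by functional equations, without introducing any new freedom.

\begin{lemma}\label{LAv}
Let $\Delta$ be $\Pi$ or $\Pi\cap H$. Fix a finite presentation of $\Delta$ on a symmetric generating set $S$. For a smooth function $f$ on $K$, consider these equations in smooth functions $y$ and $w_\delta$, $\delta\in S$:
\begin{enumerate}
\item $\delta y=y$ for $\delta\in S$;
\item the linear equations, one for each relator, which say that $\delta\mapsto w_\delta$ extends to a $1$-cocycle of $\Delta$;
\item $f=y+\sum_{\delta\in S}w_\delta$.
\end{enumerate}
They have exactly one solution. It depends linearly and continuously on $f$, and $y$ is the average of the right translates of $f$ over the closure of $\Delta$.
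\end{lemma}

\begin{proof}
By Lemma \ref{LK}(1), the solutions of (2) are $w_\delta=\delta w-w$, for a unique $w$ orthogonal to the invariant functions. Then (3) becomes $f=y+\sum_\delta(\delta-1)w$. So $y$ is the orthogonal projection of $f$ onto the invariant functions, which is the stated average. By Lemma \ref{LK}(2), $w$ exists, is unique, and depends continuously on $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Consider the following functional system on $K$, with group $\Pi$. Its main unknown is a complex function $u$, required to be invariant under the generators of $\Pi\cap H$. Add the unknowns and equations of Lemma \ref{LAv} twice: once for $\Delta=\Pi\cap H$ and $f=\gamma_0u$, with average $y_1$, and once for $\Delta=\Pi$ and $f=|u|^2$, with average $y_2$. Finally, impose $y_1=y_2u$. The solutions whose action is $\varphi$ correspond to the functions $u\in C^\infty(K/H,\mathbb C)$ such that
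\begin{equation}\label{Eig}
Au=\|u\|^2u .
\end{equation}
Denote them by $s_u$. They depend continuously on $u$, and all the unknown functions of $s_0$ vanish.

I claim that $H^1(s_0)=0$. By Lemma \ref{LK}(1), a first order deformation of $s_0$ is equivalent to one in which $\varphi$ is not deformed. Denote its first order terms by dots. Lemma \ref{LAv} gives $\dot y_1=A\dot u$, and the last equation gives $\dot y_1=0$. By Lemma \ref{LA}, $\dot u=0$. The other first order terms vanish by uniqueness in Lemma \ref{LAv}. This proves the claim.

Let $\rho:=\rho_{s_0}$ be the corresponding action on $X=K\times\SO(n)$, and let $\F$ be its suspension. By Remark \ref{RIso}, $\rho$ is real analytic and isometric, with dense orbits. By Theorem \ref{TG}(3) and Proposition \ref{PS}(2),
\[
H^1(\F;N)\simeq H^1(\Gamma,\X(X))=0 .
\]

On the other hand, every element of the sphere
\[
\Sigma_p:=\{u\in\mathcal H_{p,0}:\ \|u\|^2=c^p\}
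\]
solves \eqref{Eig}. The Laplacian acts on $\mathcal H_{p,0}$ with eigenvalue $O(p^2)$. So the $j$-th Sobolev norm on $\Sigma_p$ is $O(p^jc^{p/2})$. As $0<c<1$, the spheres $\Sigma_p$ converge to $0$ in the $C^\infty$ topology. The actions $\rho_{s_u}$, $u\in\Sigma_p$, therefore converge to $\rho$, and the corresponding foliations converge to $\F$. By Theorem \ref{TG}(1), none of these actions is topologically conjugate to $\rho$.

An equivalence between two solutions $s_u$ commutes with the dense group $\Pi$, so it is a left translation of $K$. For large $p$ one has $\dim\Sigma_p>\dim K$. Then $\Sigma_p$ contains uncountably many $K$-orbits, and so yields uncountably many topological conjugacy classes of actions. By Proposition \ref{PS}(3), some $u\in\Sigma_p$ gives a foliation which is not homeomorphic to $\F$.
\end{proof}

\section{The Foliation of a Partial Differential Equation}\label{SP}

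A functional system contains neither derivatives nor given coefficient functions. I recover derivatives from difference quotients in one more variable. The coordinates become unknowns, and they also serve to pin down the action.

\begin{proof}[Proof of Theorem \ref{TB}]
Taking derivatives as new unknowns, I may assume that $\E$ consists of polynomial equations without derivatives, together with equations $\partial u_a/\partial\theta_j=u_b$.

Let $Y:=\T^{d+1}$, with angles $\theta_1,\dots,\theta_d,\tau$. Let $\Pi$ be the free group on $t_0,\dots,t_d$, and write $\varphi_j:=\varphi(t_j)$. Introduce complex unknowns $z_0,\dots,z_d$ with the equations
\begin{equation}\label{Coord}
\begin{gathered}
|z_j|^2=1,\qquad z_k\circ\varphi_j=z_k\ \ (k\neq j),\\
z_0\circ\varphi_0=\tfrac{3+4i}{5}\,z_0,\qquad z_j\circ\varphi_j=z_0z_j\ \ (j\ge1).
\end{gathered}
\end{equation}
Call a solution \emph{normalized} if $z_0=e^{i\tau}$ and $z_j=e^{i\theta_j}$ for $j\ge1$. In that case \eqref{Coord} determines the action. For $j\ge1$, $\varphi_j$ adds $\tau$ to $\theta_j$. The map $\varphi_0$ is a rotation in $\tau$, of infinite order because $(3+4i)/5$ is not an algebraic integer.

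Add the unknowns $u_a$ and the equations $u_a\circ\varphi_0=u_a$. Add the equations of $\E$ without derivatives, with $\operatorname{Re}z_j$ and $\operatorname{Im}z_j$ in place of $\cos\theta_j$ and $\sin\theta_j$. For each equation $\partial u_a/\partial\theta_j=u_b$, add a new unknown $w$ and the equation
\begin{equation}\label{Der}
u_a\circ\varphi_j-u_a-(\operatorname{Im}z_0)\,u_b=(1-\operatorname{Re}z_0)\,w .
\end{equation}

In a normalized solution, the $u_a$ do not depend on $\tau$. The left hand side of \eqref{Der} then vanishes at $\tau=0$, with $\tau$-derivative $\partial u_a/\partial\theta_j-u_b$ there. The function $1-\cos\tau$ vanishes only at $\tau=0$, and exactly to second order. So a smooth $w$ exists iff $\partial u_a/\partial\theta_j=u_b$. It is then unique, depends linearly and continuously on $u$, and is real analytic if $u$ is. Thus the normalized solutions are the image of a topological embedding $u'\mapsto s_{u'}$ of $\Sol(\E)$. The same correspondence holds for deformations of order $\ell$.

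In any deformation of a normalized solution, $(z_1,\dots,z_d,z_0)$ is a map $Y\to Y$ which deforms the identity. Conjugation by this map normalizes the deformation. Moreover, an equivalence between normalized solutions, or between normalized deformations, preserves the coordinates and so is the identity.

Now apply Proposition \ref{PS} to $\rho:=\rho_{s_u}$. Let $\mathcal U$ consist of the $u'$ with $\rho_{s_{u'}}\in\mathcal N$, and let $\F_{u'}$ be the corresponding foliation. The map $\mathcal U\to\Teich(M)$ is continuous. By Theorem \ref{TG}(1), distinct solutions give actions which are not topologically conjugate. Proposition \ref{PS}(3) then gives injectivity, and also statement (2).

Let $u'\in\mathcal U$. Apply successively Proposition \ref{PS}(1), Theorem \ref{TG}(2), and normalization. It follows that every small deformation of $\F_{u'}$ is isotopic to $\F_{u''}$ for a small deformation $u''$ of $u'$. The projection $\Fol(M)\to\Teich(M)$ is open, being the quotient by a group of homeomorphisms. Hence $\mathcal U\to\Teich(M)$ is open, which proves (1).

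Statement (3) follows from normalization, Theorem \ref{TG}(3) and Proposition \ref{PS}(2). Statement (4) follows from Remark \ref{RIso}.
\end{proof}

\section{Formal and Smooth Deformations}\label{SEx}

In this section $(\theta,\eta)$ are the angles on $\T^2$, and subscripts $\theta,\eta$ denote derivatives. The first two systems have complex unknowns $U,h,W_1,W_2$, and both contain the equations
\begin{equation}\label{Bd}
h_\eta=0,\qquad U-h=(e^{i\eta}-1)W_1,\qquad U-|h|^2h=(e^{i\eta}+1)W_2 .
\end{equation}
For a given $U$, these can be solved iff
\begin{equation}\label{Bd2}
U(\theta,\pi)=|U(\theta,0)|^2\,U(\theta,0).
\end{equation}
In that case $h=U(\cdot,0)$, and $W_1,W_2$ are obtained by division, which is continuous and preserves smooth paths. The linearization of \eqref{Bd} at the zero solution gives $\dot U(\theta,\pi)=0$, and it determines $\dot h,\dot W_1,\dot W_2$ linearly from $\dot U$.

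\begin{proof}[Proof of Theorem \ref{TC}]
(1) Let $\E_1$ consist of \eqref{Bd} and
\begin{equation}\label{CR}
\sin\theta\;U_\eta+i\sin\eta\;U_\theta=0 .
\end{equation}
The complement of $\{\sin\theta\sin\eta=0\}$ consists of four open squares. On each of them, \eqref{CR} is the Cauchy-Riemann equation in the coordinate $\zeta=\cos\eta+i\cos\theta$. Each square has an edge on $\eta=\pi$. A solution $\dot U$ of the linearized system at zero vanishes on that edge, so it vanishes identically by Schwarz reflection. Hence the linearized system has only the zero solution.

For $t>0$, put
\[
U^t:=\exp\frac{\cos\eta+i\cos\theta-2}{t}.
\]
This is a holomorphic function of $\zeta$, so it solves \eqref{CR}. It solves \eqref{Bd2}, both sides being $\exp((i\cos\theta-3)/t)$. Every derivative of $U^t$ in $(t,\theta,\eta)$ is bounded by $e^{-1/t}$ times a polynomial in $1/t$. With $U^0:=0$, one gets an injective smooth path of solutions. Apply Theorem \ref{TB} to the zero solution, and restrict to small $t$.

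(2) Let $\E_2$ consist of \eqref{Bd} and
\[
U_\eta=i\sin\eta\;U_\theta,\qquad(|h|^2)_\theta=0,\qquad h\,h_{\theta\theta}=h_\theta^2 .
\]
By the first equation, the $j$-th Fourier coefficient of $U$ in $\theta$ is a constant multiple of $e^{j\cos\eta}$. If $\dot U(\theta,\pi)=0$, it follows that $\dot U=0$. So the linearized system at zero again has only the zero solution.

By the other two equations, $h=\beta e^{ip\theta}$ for some $\beta\in\mathbb C$ and $p\in\Z$. Therefore $U=\beta e^{p(\cos\eta-1+i\theta)}$, and \eqref{Bd2} says that $\beta=0$ or $|\beta|=e^{-p}$. The nonzero solutions converge to zero as $p\to+\infty$. The continuous function $|\beta|$ on $\Sol(\E_2)$ takes countably many values, and vanishes only at the zero solution. So that solution is a connected component, but is not isolated. It thus has no connected neighborhood.

Let $\F_2$ be the foliation which Theorem \ref{TB} associates with it. If $\Fol(M)$ were locally connected at $\F_2$, a small connected neighborhood would project to a connected neighborhood of zero in $\mathcal U\subset\Teich(M)$. This is impossible.

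(3) Let $\E_3$ be the following system in real unknowns $a,u$:
\[
a_\theta=a_\eta=0,\qquad u-aLu=\cos\theta,\qquad\text{where }L:=\cos\eta\,\sin\theta\,\frac{\partial}{\partial\theta}.
\]
I claim that $(0,\cos\theta)$ is its only solution. Suppose that the constant $a$ is not zero. In the coordinate $y=\tan(\theta/2)$, one has
\[
L=\cos\eta\;y\frac{\partial}{\partial y},\qquad\cos\theta=\frac{1-y^2}{1+y^2}.
\]
Choose an even integer $j>1/|a|$, and $\eta$ with $ja\cos\eta=1$. For this $\eta$, the Taylor coefficient of $y^j$ in $u-aLu$ is zero, while in $\cos\theta$ it is $\pm2$. This proves the claim.

The solutions of the linearized system are the multiples of $(1,L\cos\theta)$. The multiple by $\lambda\in\R$ is tangent to the formal solution
\[
a=\lambda\eps,\qquad u=\sum_{j\ge0}(\lambda\eps)^jL^j\cos\theta .
\]
By Theorem \ref{TB}(1), the associated foliation $\F_3$ is rigid. By Theorem \ref{TB}(3), $H^1(\F_3;N)\simeq\R$, and every class in it extends to all orders.
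\end{proof}

\begin{remark}
The deformation cohomology of the Lie algebroid $T\F$ in degree two is $H^1(\F;N)$ \cite{cm}. So Theorem \ref{TC}(1) also gives a Lie algebroid over a closed manifold which has no nontrivial infinitesimal deformation, but has a nontrivial smooth one.
\end{remark}

\part{Appendix}
\appendix

\section{Kazhdan Groups}

A \emph{Kazhdan group} is a discrete group with property (T). I use the following standard facts \cite{bhv}. Finite groups, products of two Kazhdan groups, and lattices in simple Lie groups of real rank at least $2$ are Kazhdan. The first cohomology of a Kazhdan group with coefficients in any orthogonal representation on a Hilbert space vanishes. The results below are known, and are recalled in the form used above.

\begin{lemma}[cf.~\cite{lz}]\label{LK}
Let a Kazhdan group $\Delta$ act isometrically on a closed manifold $X$. Let $E$ be $C^\infty(X)$ or $\X(X)$, and let $E_0\subset E$ be the $L^2$-orthogonal complement of the invariants. Then
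\begin{enumerate}
\item every $1$-cocycle $\Delta\to E$ is the coboundary of a unique element of $E_0$;
\item for a finite symmetric generating set $S$, the operator $\sum_{\delta\in S}(1-\delta)$ is a topological automorphism of $E_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the Sobolev completions $E^j$ by means of the Laplacian, which commutes with $\Delta$. Each $E^j$ is an orthogonal representation. The $L^2$-projection onto the invariants commutes with the Laplacian, so it is the orthogonal projection in every $E^j$. Let $E^j_0$ be its kernel.

A cocycle is the coboundary of a unique element of $E_0^j$. By uniqueness, this element does not depend on $j$, so it is smooth. This proves (1). The operator in (2) is self-adjoint on $E_0^j$, with quadratic form $\frac12\sum_\delta\|w-\delta w\|_j^2$. By property (T), this form is bounded below by a positive multiple of $\|w\|_j^2$. So the operator has a bounded inverse on each $E_0^j$.
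\end{proof}

\begin{proposition}\label{PK}
Let a Kazhdan group act isometrically on a closed manifold $X$. Every small deformation of the action is conjugate to it by a small deformation of $\mathrm{id}_X$. The same holds for deformations of order $\ell$.
\end{proposition}

\begin{proof}
The first statement is the $C^{\infty,\infty}$ local rigidity theorem of Fisher and Margulis \cite[Theorem 1.1]{fm}. For the second, suppose that the deformation is trivial modulo $\eps^j$, with $j\ge1$. Its coefficient of $\eps^j$ is a cocycle with values in $\X(X)$. By Lemma \ref{LK}(1), conjugation by some $\exp(\eps^j\xi)$ removes it. Conclude by induction.
\end{proof}

\begin{lemma}[cf.~\cite{mar,sul}]\label{LAr}
Consider the positive definite form
\[
|z_1|^2+\dots+|z_{n-2}|^2+\sqrt2\,\bigl(|z_{n-1}|^2+|z_n|^2\bigr).
\]
For $n\geq5$, the matrices over $\Z[\sqrt2]$ in its special orthogonal group form a dense, finitely presented Kazhdan subgroup. For $n\ge4$, so do the matrices over $\Z[\sqrt2,i]$ in its special unitary group.
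\end{lemma}

\begin{proof}
I use the basic theorems on arithmetic groups \cite{mor}. The substitution $\sqrt2\mapsto-\sqrt2$ identifies the subgroup with a lattice in $\SO(n-2,2)$ or $\SU(n-2,2)$. This lattice is cocompact, because the original form is definite, and hence finitely presented. The ambient Lie algebra is simple of real rank $2$, so the lattice is Kazhdan. By the Borel density theorem it is Zariski dense, and Galois conjugation preserves this property. Closed subgroups of compact linear groups are real algebraic. So the original subgroup is dense.
\end{proof}

\end{document}
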